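# Quantum unique ergodicity and the spectrum of damped waves for almost every Anosov metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every smooth Anosov metric on a closed manifold, in any dimension, is quantum uniquely ergodic. "Almost every" refers to an explicit probability measure on smooth conformal factors. In particular, the Rudnick–Sarnak conjecture holds for a $C^\infty$-dense set of negatively curved metrics. For the same metrics and every smooth damping, all high-frequency eigenvalues of the damped wave equation lie asymptotically in the band given by the classical decay rates. Every nonzero nonnegative damping therefore gives exponential energy decay for regular data. Both results follow from square-root cancellation in the damped propagator at arbitrarily large multiples of the Ehrenfest time.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $d\ge2$. A smooth metric $g$ is *Anosov* if its geodesic flow $\varphi^t$ on $S^*M$ is Anosov, as it is in negative curvature. Write $\mu_L$ for the Liouville probability measure, $\psi^u$ for the infinitesimal unstable Jacobian, and $\Pr$ for topological pressure.

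### 1.1 Previous results

**Damped waves.** For $a\in C^\infty(M;\mathbb R)$, the eigenvalues of $(\partial_t^2-\Delta+2a\partial_t)u=0$ are the $\tau\in\mathbb C$ for which
$$\mathcal P(\tau)=-\Delta-\tau^2-2ia\tau$$
is not invertible. Sjöstrand [Sj] proved that $\operatorname{Im}\tau$ is close to $-\bar a$ for most eigenvalues, where $\bar a$ is the mean of $a$. Anantharaman [An10] bounded the number of exceptions by a smaller power of the frequency. Gong [Go], whose paper is our starting point, showed that most eigenvalues lie in a logarithmically shrinking region. These arguments stop at the Ehrenfest time and do not locate the exceptional eigenvalues.

As for all eigenvalues, Lebeau [Le] bounded $\limsup\operatorname{Im}\tau$ by $-\min_\mu\int a\,d\mu$, where $\mu$ runs over invariant probability measures. Schenck [Sc] obtained the bound $\Pr(-a-\psi^u/2)$; see also [No11]. A spectral gap for every nonzero $a\geq0$ is known on surfaces, by Jin [Ji] and Dyatlov–Jin–Nonnenmacher [DJN].

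**Eigenfunctions.** There is a similar gap between "most" and "all". Most Laplace eigenfunctions equidistribute in $S^*M$, by the theorem of Shnirelman, Zelditch and Colin de Verdière. The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak [RS] asserts that in negative curvature all of them do. See [No26] for a recent survey.

Lindenstrauss [Li] proved QUE for Hecke eigenfunctions on compact arithmetic surfaces. Without arithmetic assumptions, semiclassical measures are known to satisfy entropy lower bounds [An08, AN, Ri], and to have full support on surfaces [DJ, DJN]. Chatterjee and Galkowski [CG] obtained QUE after a small nonlocal random perturbation of the Laplacian. To my knowledge, no Anosov metric was known for which every eigenbasis equidistributes.

### 1.2 New results

Fix a real orthonormal eigenbasis $(e_j)_{j\ge1}$ of the Laplacian of some reference metric, ordered by eigenvalue. Fix numbers $c_j>0$ such that
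$$c_j=O(j^{-k})\ \text{ for every }k,\qquad \log(1/c_j)=O(j^\epsilon)\ \text{ for every }\epsilon>0. \tag{1}$$
An example is $c_j=c\,e^{-(\log j)^2}$. Give $\Omega=[-1,1]^{\mathbb N}$ the product $\mathbb P$ of the uniform probability measures. For any smooth metric $g_*$, put
$$g_\omega=\exp\Big(2\sum_jc_j\omega_je_j\Big)g_*,\qquad \Omega_A=\{\omega\in\Omega: g_\omega\text{ is Anosov}\}.$$
Each $g_\omega$ is a fixed $C^\infty$ metric, independent of the frequency. The set $\Omega_A$ is open. In the example, it is all of $\Omega$ if $g_*$ is Anosov and $c$ is small.

**Theorem 1 (QUE).** *For almost every $\omega\in\Omega_A$, the metric $g=g_\omega$ has the following property. Suppose that $\lambda_n\to\infty$, $\|u_n\|_{L^2}=1$, and*
$$\|(\Delta_g+\lambda_n^2)u_n\|_{L^2}=o(\lambda_n/\log\lambda_n).$$
*Then for every classical pseudodifferential operator $A$ of order zero, with principal symbol $\sigma_A$,*
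$$\langle Au_n,u_n\rangle\longrightarrow\int_{S^*M}\sigma_A\,d\mu_L.$$
*In particular, this holds for every orthonormal eigenbasis of $\Delta_g$.*

One measure works for every $g_*$, so this is "almost every" in the sense of prevalence [HSY]. Since $\mathbb P$ has full support, every Anosov metric is a $C^\infty$ limit of QUE metrics in its conformal class. On surfaces the quasimode width is optimal: for every $\epsilon>0$, some quasimodes of width $\epsilon\lambda/\log\lambda$ put positive mass on a closed geodesic [EN].

Arguing by contradiction, Theorem 1 also gives, for every nonempty open set $O$ and all large $\lambda$,
$$\|u\|_{L^2(M)}\le C\|u\|_{L^2(O)}+C\frac{\log\lambda}{\lambda}\|(\Delta_g+\lambda^2)u\|_{L^2(M)}.$$
This is the estimate of [DJ, DJN], now in all dimensions for almost every metric.

For a smooth function $q$ on $S^*M$, define the *classical growth rate*
$$\beta_g(q)=\lim_{t\to\infty}\frac1{2t}\log\int_{S^*M}\exp\Big(2\int_0^t\operatorname{Re}q\circ\varphi^s\,ds\Big)d\mu_L=\tfrac12\Pr(2\operatorname{Re}q-\psi^u). \tag{2}$$

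**Theorem 2 (damped waves).** *For almost every $\omega\in\Omega_A$, the following hold for $g=g_\omega$ and all $a\in C^\infty(M;\mathbb R)$ simultaneously.*

1. *For every $\epsilon>0$, all but finitely many eigenvalues satisfy*
$$-\tfrac12\Pr(2a-\psi^u)-\epsilon\le\operatorname{Im}\tau\le\tfrac12\Pr(-2a-\psi^u)+\epsilon.$$
2. *If $a\ge0$ and $a\not\equiv0$, then for every $s>0$ there are $C,c>0$ such that all solutions satisfy, for $t\geq 0$,*
$$\|\nabla u(t)\|_{L^2}+\|\partial_tu(t)\|_{L^2}\le Ce^{-ct}\|(u(0),\partial_tu(0))\|_{H^{1+s}\times H^s}.$$

By the variational principle, the upper edge of the band is
$$\sup_\mu\Big[-\int a\,d\mu+\tfrac12\Big(h_{KS}(\mu)-\int\psi^u\,d\mu\Big)\Big].$$
It is at most Lebeau's bound, by Ruelle's inequality. It is strictly below Schenck's bound, because equilibrium states of Hölder potentials have positive entropy. For a weak damping $sa$, the band has width $O(s^2)$, whereas Lebeau's band has width proportional to $s$. The upper edge corresponds to the classical decay rate studied numerically by Nonnenmacher and Schenck [NS].

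The theorems say nothing about a prescribed metric, such as one of constant curvature. We obtain no rate in Theorem 1, and we do not show that the band in Theorem 2 is filled.

### 1.3 Method and credit

Let $1/h$ be the frequency and $T=K\log(1/h)$, with $K$ arbitrarily large. At time $T$, the damped propagator is a sum over exponentially many geodesics. A conformal change of size $hT^{O(1)}$ randomizes their phases. Two geodesics remain correlated only if one lies in a very thin tube around the other, and such a tube contains only $e^{\epsilon T}$ of them.

The mean square is therefore bounded by its diagonal part, up to a factor $e^{\epsilon T}$. Passing to operator norms and to almost sure bounds costs a fixed power of $h$, which is negligible for large $K$. This gives Theorem 2.

For QUE, we use the observable as a damping with a complex coupling constant. Imaginary coupling gives a unitary propagator, and a harmonic measure estimate then bounds the derivative at zero coupling.

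Several ingredients have precedents. The diagonal approximation is due to Berry [Be]. Long-time WKB analysis in this setting goes back to [An08, AN]. Frequency-dependent perturbations were used in [ER, IV, Mo]; in particular, Moy [Mo] justifies a diagonal approximation for times up to a small multiple of $\log(1/h)$. Drach and Kaloshin [DK] use random conformal factors to separate lengths of closed geodesics. The complex interpolation is in the spirit of [SBT, GLSS].

## 2. Setting and the propagator estimate

The family $\{g_\omega\}$ is compact in $C^\infty$. Theorems 1 and 2 are invariant under constant rescaling of the metric. We therefore multiply $g_*$ by a large constant and assume that **every $g_\omega$ has injectivity radius greater than 10**. All constants may depend on this family.

### 2.1 Standard facts about Anosov metrics

Let $\pi:\widetilde M\to M$ be the universal cover of an Anosov manifold. For $y\in\widetilde M$, put
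$$\rho=\operatorname{dist}(y,\cdot),\qquad X=\nabla\rho,$$
and let $\Phi_s$ be the flow of $X$.

**(F1)** There are no conjugate points [Kl], so $\rho$ is smooth away from $y$. By Riccati comparison, $|\nabla^2\rho|\le C$ on $\{\rho\ge1\}$, where $C$ depends only on a lower curvature bound [Eb].

**(F2)** There is $m\ge1$ such that every perpendicular Jacobi field with $Y(0)=0$ along a unit speed geodesic satisfies
$$|Y(s)|\le m|Y(t)|\qquad(1\le s\le t). \tag{3}$$
See [Eb]. To recall the reason, the vertical bundle is transverse to the stable bundle. So the vertical vector $w=(0,Y'(0))$ and its unstable component $w^u$ satisfy $|d\varphi^tw|\asymp|d\varphi^tw^u|$ for $t\ge0$. By (F1), $|d\varphi^tw|\asymp|Y(t)|$ for $t\ge1$.

**(F3)** The limit in (2) exists and equals the stated pressure. The measure $\mu_L$ is the unique equilibrium state of $-\psi^u$ [BR, Ki]. Hence, for real $q$, the convex function $s\mapsto\beta_g(sq)$ vanishes at $0$ and has derivative $\int q\,d\mu_L$ there.

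### 2.2 Operators

We let all operators act on half-densities, so that $L^2(M)$ does not depend on the metric. We use the standard semiclassical calculus [Zw].

Define $\operatorname{Op}_h$ by Weyl quantization in small convex charts, with cutoffs $\psi_i$ on both sides and $\sum\psi_i^2=1$. Real symbols then give self-adjoint operators, and functions of $x$ give multiplication operators. We take the charts to have diameter at most $1/2$ in every $g_\omega$. The kernels are then supported near the diagonal, so the operators lift to $\widetilde M$.

Let $\Sigma$ be the closed manifold obtained by one-point compactification of each fibre of $T^*M$, and let $\mathcal Q=C^\infty(\Sigma;\mathbb C)$. Fix a real $\chi_*\in C_c^\infty(T^*M)$ equal to $1$ near $\{|\xi|_{g_\omega}\le2\}$ for all $\omega$. For $q\in\mathcal Q$, put
$$Q=\operatorname{Op}_h(\chi_*q),\qquad P_g=-\tfrac12h^2\Delta_g,\qquad U_{g,q}(t)=\exp(-itP_g/h+tQ),$$
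$$\Pi_{g,\delta}=\mathbf 1_{[1-\delta,1+\delta]}\big(h\sqrt{-\Delta_g}\big).$$
For $t\geq0$ we have $\|U_{g,q}(t)\|\le e^{t\|Q\|}\le e^{Ct}$, uniformly for $q$ in bounded subsets of $\mathcal Q$. By the Dyson series, $U_{g,q}(t)$ is holomorphic in $q$. We define $\beta_g(q)$ by restricting $q$ to the cosphere bundle of $g$.

We also use the following consequence of the short-time wave parametrix [So, Lemma 5.1.3].

**(F4)** Let $\vartheta(s)=\int\alpha(t)e^{-its}dt$, where $\alpha\in C_c^\infty((2,3))$ and $\int\alpha=1$. The kernel of $\vartheta(\sqrt{-\Delta_g}-\lambda)$ is
$$\lambda^{(d-1)/2}e^{i\lambda\operatorname{dist}(x,y)}b(x,y,\lambda)+O(\lambda^{-\infty}).$$
Here $b$ is bounded in $C^\infty(M\times M)$ and supported in $\{2\le\operatorname{dist}(x,y)\le3\}$. The bounds are uniform over the compact family $\{g_\omega\}$.

Our main estimate is the following.

**Theorem 3.** *For almost every $\omega\in\Omega_A$, the following holds for $g=g_\omega$. Given $q_0\in\mathcal Q$, $\beta>\beta_g(q_0)$ and $K\in\mathbb N$, there are $\delta,h_0>0$ and a neighbourhood $\mathcal N$ of $q_0$ in $\mathcal Q$ such that*
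$$\|U_{g,q}(T)\Pi_{g,\delta}\|\le h^{-d}e^{\beta T},\qquad T=K\log(1/h),$$
*for all $q\in\mathcal N$ and all $h<h_0$ with $1/h\in\mathbb N$.*

The essential point is that the power $h^{-d}$ does not depend on $K$. We prove Theorem 3 in Sections 3–5, and deduce Theorems 1 and 2 in Sections 6 and 7.

## 3. Counting correlated geodesics

Let $g=g_\omega$ be Anosov, and let $y\in\widetilde M$, $x\in M$ and $v\in[1/2,2]$. Put $\ell=vT$ and
$$\Gamma_x=\{z\in\pi^{-1}(x):2\le\rho(z)-\ell\le3\}.$$
Volume comparison gives $\#\Gamma_x\le e^{CT}$. Each $z\in\Gamma_x$ defines a unit speed geodesic starting at $x$:
$$\gamma_z(s)=\pi(\Phi_{-s}z),\qquad0\le s\le\ell.$$
Given $J$, put
$$L(z)=\Big(v\int_0^\ell e_j(\gamma_z(s))\,ds\Big)_{1\le j\le J}\in\mathbb R^J. \tag{4}$$

**Lemma 4.** *For every $\epsilon>0$ there are $B,T_0$, independent of $\omega,x,y,v$, with the following property. If $T\ge T_0$ and $J=\lceil T^B\rceil$, then for every $z\in\Gamma_x$,*
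$$\#\{z'\in\Gamma_x:|L(z')-L(z)|\le T^{-B}\}\le e^{\epsilon T}.$$

**Proof.** Let $p\ge3$, to be chosen at the end, and put
$$r=T^{-p},\qquad B=(2d+1)p+2.$$
Write $\gamma=\gamma_z$ and $\gamma'=\gamma_{z'}$, where $z'$ belongs to the set being counted.

*Step 1: every point of $\gamma'$ is within distance $r$ of $\gamma$.* Otherwise, some ball of radius $r$ centred on $\gamma'$ misses $\gamma$. Choose $0\le f\le1$ supported in that ball, equal to $1$ on the concentric ball of radius $r/2$, with $\|f\|_{C^{2d}}\le Cr^{-2d}$. Then
$$\int_{\gamma'}f-\int_\gamma f\ge r/2.$$
Let $f_J$ be the projection of $f$ onto the span of $e_1,\dots,e_J$. Sobolev embedding and Weyl's law give
$$\|f-f_J\|_\infty\le C\|f-f_J\|_{H^d}\le CJ^{-1}\|f\|_{H^{2d}}\le CT^{-B}r^{-2d}.$$
Cauchy–Schwarz gives
$$\Big|\int_{\gamma'}f_J-\int_\gamma f_J\Big|\le v^{-1}\|f\|_{L^2}|L(z')-L(z)|\le CT^{-B}.$$
Hence $r/2\le CT^{1-B}r^{-2d}=Cr/T$, which is false for large $T$.

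*Step 2: $\gamma'$ follows pieces of $\gamma$ for a long time.* Choose $\Lambda>0$ such that $e^{\Lambda|t|}$ is a Lipschitz constant for the time-$t$ geodesic flow of every $g_\omega$. Put
$$\ell_0=(p-2)\Lambda^{-1}\log T,$$
and extend both geodesics to $\mathbb R$. We claim that for each $s\in[0,\ell-1]$ there are an integer $t\in[-2,\ell+2]$ and a sign such that
$$\operatorname{dist}\big(\gamma'(s+\sigma),\gamma(t\pm\sigma)\big)\le1\qquad(0\le\sigma\le\ell_0+1). \tag{5}$$

Cut $\gamma|_{[0,\ell]}$ into $n=\lceil\ell\rceil$ arcs of length at most $1$. By Step 1, two of the $n+1$ points $\gamma'(s+i/n)$, $0\le i\le n$, are within $r$ of the same arc. Thus there are $s_1,s_2\in[s,s+1]$ and $t_1,t_2\in[0,\ell]$ with
$$s_2-s_1\ge1/n,\qquad|t_2-t_1|\le1,\qquad\operatorname{dist}(\gamma'(s_i),\gamma(t_i))\le r.$$
The map $(x_1,x_2)\mapsto\exp_{x_1}^{-1}x_2\in TM$ is uniformly smooth on $\{\operatorname{dist}\le5\}$. So $(s_2-s_1)\dot\gamma'(s_1)$ and $(t_2-t_1)\dot\gamma(t_1)$ are within $Cr$ of each other. After normalization, $\dot\gamma'(s_1)$ is within $CrT$ of $\pm\dot\gamma(t_1)$.

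For times of absolute value at most $\ell_0+1$, the orbits of these two vectors stay within
$$CrTe^{\Lambda(\ell_0+1)}\le C'/T$$
of each other. Taking for $t$ a nearest integer to $t_1\pm(s-s_1)$ proves (5).

*Step 3: coding.* For each $s\in\{0,\ell_0,2\ell_0,\dots\}\cap[0,\ell-1]$, choose a pair $(t,\pm)$ as in (5). Call the resulting list the code of $z'$. The number of possible codes is at most
$$(5T)^{2T/\ell_0+1}=\exp\Big[\Big(\frac{2\Lambda}{p-2}+o(1)\Big)T\Big].$$
Choose $p$ so that $2\Lambda/(p-2)<\epsilon$. It remains to show that the code determines $z'$.

Suppose $z'$ and $z''$ have the same code. The intervals $[s,s+\ell_0+1]$ cover $[0,\ell]$, so $\operatorname{dist}(\gamma_{z'}(s),\gamma_{z''}(s))\le2$ on all of $[0,\ell]$. Let $\kappa$ be the deck transformation with $\kappa z''=z'$. The lifts $\Phi_{-s}z'$ and $\kappa\Phi_{-s}z''$ start at the same point. Whenever their distance is less than $10$, it equals the distance between their projections. By continuity it is therefore always at most $2$.

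At $s=\ell$, these lifts are within $3$ of $y$ and of $\kappa y$ respectively. Hence $\operatorname{dist}(y,\kappa y)\le8$. So $\kappa$ is the identity and $z'=z''$. ∎

## 4. The mean-square estimate

Fix $m,K\in\mathbb N$, $q_0\in\mathcal Q$, $\beta\in\mathbb R$ and $\epsilon>0$. Let $G=G(m,q_0,\beta)$ be the set of $\omega\in\Omega_A$ for which $g_\omega$ satisfies (3) and
$$\int_{S^*M}\exp\Big(2\int_0^t\operatorname{Re}q_0\circ\varphi^s\,ds\Big)d\mu_L\le me^{2\beta t}\qquad(t\ge0). \tag{6}$$
This set is relatively closed in $\Omega_A$.

Take $B$ from Lemma 4, and put
$$T=K\log(1/h),\qquad J=\lceil T^B\rceil,\qquad R=T^{B+1},\qquad\mathcal B=[-RT,RT]^J.$$
For $\eta\in\mathbb R^J$, write
$$V_\eta=\sum_{j\le J}\eta_je_j,\qquad g^\eta=e^{2hV_\eta}g.$$
Let $\nu_{\bar\eta}$ be the Gaussian probability measure on $\mathbb R^J$ with mean $\bar\eta$ and covariance $R^2\,\mathrm{Id}$.

**Proposition 5.** *There is $\delta\in(0,1/4)$, depending only on $q_0$ and $\epsilon$, with the following property. Let $\mathcal S\subset\mathcal Q$ be a bounded set on which $\|q-q_0\|_\infty\le\epsilon$. Then there is $h_0>0$ such that*
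$$\int_{2\mathcal B}\|U_{g^\eta,q}(T)\Pi_{g^\eta,\delta}\|^2\,d\nu_{\bar\eta}(\eta)\le h^{-d}e^{(2\beta+6\epsilon)T}$$
*whenever $h<h_0$, $q\in\mathcal S$, $\bar\eta\in\mathcal B$, and $g=g_\omega$ with $\omega\in G$.*

The proof occupies the rest of this section. All geometric objects refer to $g$, and we identify half-densities with functions using the volume of $g$. Estimates are uniform in $\omega\in G$, $q\in\mathcal S$, $\bar\eta\in\mathcal B$, and the parameters $x,y,v$.

We write $\operatorname{poly}(T)$ for a bound $CT^C$ with $C$ independent of $h$. Note that $e^{CT}$ is a power of $h$, while $h\operatorname{poly}(T)\to0$. Since $\|e_j\|_{C^k}$ grows polynomially in $j$, each $C^k$ norm of $V_\eta$ is at most $\operatorname{poly}(T)$ for $\eta\in2\mathcal B$.

### 4.1 Reduction to spherical waves

Let $\eta\in2\mathcal B$ and $U=U_{g^\eta,q}(T)$. The metrics $g^\eta$ are bounded in $C^\infty$, and $g^\eta-g\to0$ uniformly. Consequently
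$$\|(1-\Pi_{g,2\delta})\Pi_{g^\eta,\delta}\|=O(h^\infty).$$
Indeed, one can insert between the two factors smooth spectral cutoffs of $P_g$ and $P_{g^\eta}$. These are pseudodifferential operators with uniformly separated wavefront sets.

Put $Z_v=\vartheta(\sqrt{-\Delta_g}-v/h)$. Since $\vartheta(0)=1$, the spectral theorem gives
$$\Pi_{g,2\delta}\le Ch^{-1}\int_{|v-1|\le2\delta}Z_vZ_v^*\,dv.$$
Also $\|U\Pi_{g,2\delta}\|^2\le\operatorname{tr}(U\Pi_{g,2\delta}U^*)$. Computing the Hilbert–Schmidt norm of $UZ_v$ with (F4), we obtain
$$\|U\Pi_{g^\eta,\delta}\|^2\le Ch^{-d}\int_{|v-1|\le2\delta}\int_M\|Uw_{y,v}\|^2\,dy\,dv+O(h^\infty), \tag{7}$$
where
$$w_{y,v}(x)=e^{iv\operatorname{dist}(x,y)/h}\,b(x,y,v/h).$$
These functions do not depend on $\eta$.

Fix $v$ and $y$, and choose a lift of $y$, also denoted $y$. Let $\pi_*$ denote summation over the fibres of $\pi$. Then $w_{y,v}=\pi_*(e^{iv\rho/h}b_{\rm in})$, where $b_{\rm in}$ is bounded in $C^\infty$ and supported in $\{2\le\rho\le3\}$.

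### 4.2 Polynomial bounds on derivatives

**Lemma 6.** *For each $k\ge1$ there is $C_k$ such that:*

1. *$|\nabla^k\rho|\le C_k\rho^{C_k}$ on $\{\rho\ge1\}$.*
2. *If $f$ is smooth, $s\ge0$ and $\rho(z)-s\ge1$, then*
$$|\nabla^k(f\circ\Phi_{-s})(z)|\le C_k\rho(z)^{C_k}\max_{j\le k}|\nabla^jf(\Phi_{-s}z)|.$$

**Proof.** The map $d\Phi_{-s}$ preserves $X$ and $X^\perp$. On $X^\perp$ it sends $Y(\rho)$ to $Y(\rho-s)$, where $Y$ is a Jacobi field vanishing at $y$. By (3), $\|d\Phi_{-s}\|\le m$ where $\rho-s\ge1$.

Let $\mathcal L_X$ be the Lie derivative. If a covariant $k$-tensor $A$ solves $(\partial_s+\mathcal L_X)A=A'$, then integration along the flow gives
$$|A(s,z)|\le m^k\Big(|A(0,\Phi_{-s}z)|+\int_0^s|A'(s-\sigma,\Phi_{-\sigma}z)|\,d\sigma\Big). \tag{8}$$

Part 1 holds for $k=1,2$ by (F1). For $k\ge3$, differentiate $\frac12|\nabla\rho|^2=\frac12$ covariantly $k$ times and commute derivatives. The terms containing derivatives of $\rho$ of order at least $k$ are $\nabla_X\nabla^k\rho$, and the $k$ terms in which $\nabla X$ acts on one slot of $\nabla^k\rho$. Their sum is $\mathcal L_X\nabla^k\rho$.

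Hence $\mathcal L_X\nabla^k\rho$ is a universal polynomial in the $\nabla^j\rho$ with $1\le j<k$, the curvature, and its covariant derivatives. On $\{\rho=1\}$, the tensor $\nabla^k\rho$ is uniformly bounded. Part 1 follows by induction from (8), with $A=\nabla^k\rho$ and $s=\rho(z)-1$.

For part 2, the function $f_s=f\circ\Phi_{-s}$ solves $(\partial_s+X)f_s=0$. The commutator $[\mathcal L_X,\nabla]$ has order zero, with coefficients built from $\nabla^2X$, $X$ and the curvature. Thus $(\partial_s+\mathcal L_X)\nabla^kf_s$ is linear in the $\nabla^jf_s$ with $j<k$. By part 1, its coefficients are polynomially bounded in $\rho$. Induction and (8) finish the proof. ∎

### 4.3 The WKB solution

Put
$$D=\{(t,z):0\le t\le T,\ 1\le\rho(z)-vt\le4\}.$$
Call a function or tensor on $D\times\mathbb R^J$ *tame* if both of the following hold:

- It is a polynomial in $\eta$ whose degree is bounded independently of $h$.
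- For each $k$, the $k$-th covariant derivatives in $z$ of its coefficients are bounded by $\operatorname{poly}(T)$.

Such a polynomial has at most $\operatorname{poly}(T)$ monomials. Tameness is preserved by sums, products and $\nabla$. By Lemma 6, it is also preserved by the operator
$$(If)(t,z)=\int_0^tf(t-s,\Phi_{-vs}z)\,ds,$$
which satisfies $(\partial_t+vX)If=f$ and $If|_{t=0}=0$. The quantities $V_\eta$, $d\rho$, $q(z,v\,d\rho)$ and $b_{\rm in}\circ\Phi_{-vt}$ are tame.

Write $V=V_\eta$. On half-densities, the conformal change formula reads
$$P_{g^\eta}=e^{-hV}\big(P_g+\tfrac12h^2W\big)e^{-hV},\qquad W=\tfrac{d-2}{2}h\Delta V+\tfrac{(d-2)^2}{4}h^2|\nabla V|^2.$$
We also have
$$e^{-iv\rho/h}P_ge^{iv\rho/h}=\tfrac12v^2-ihv\big(X+\tfrac12\Delta\rho\big)-\tfrac12h^2\Delta.$$

Put $S=v\rho-v^2t/2$, and lift $\mathcal D=\partial_t+\frac ihP_{g^\eta}-Q$ to $\widetilde M$. On functions supported in $\{2\le\rho-vt\le3\}$ we have, for every $N$,
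$$e^{-iS/h}\mathcal De^{iS/h}=\partial_t+vX+\tfrac v2\Delta\rho-q(z,v\,d\rho)-iv^2V+\sum_{k=1}^{N-1}h^kD_k+h^N\mathcal R_N. \tag{9}$$
Here the $D_k$ are differential operators in $z$ with tame coefficients. For $\eta\in2\mathcal B$, the function $\mathcal R_Nf$ is supported in $D$, and
$$\|\mathcal R_Nf\|_\infty\le\operatorname{poly}(T)\,\|f\|_{C_z^{k_N}}$$
for some $k_N$.

To justify (9) for the term $P_{g^\eta}$, apply Taylor's formula to $e^{-hV}$. For the term $Q$, it is the usual expansion of a pseudodifferential operator on a WKB state, and we only need to check how the constants depend on $\rho$. In a chart, write $\rho(z')-\rho(z)=\langle\Xi(z,z'),z'-z\rangle$, where $\Xi$ is the average of $d\rho$ on the segment $[z,z']$. Then translate the frequency variable by $v\Xi$. The phase becomes $\langle z-z',\xi\rangle$. The amplitude multiplying $f(z')$ has uniformly bounded support, and its derivatives are bounded by $\operatorname{poly}(T)$ by Lemma 6. Stationary phase for this fixed quadratic phase gives the stated coefficients and remainder.

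Define the tame function
$$F=I\big(-\tfrac v2\Delta\rho+q(\cdot,v\,d\rho)+iv^2V_\eta\big).$$
Conjugation by $e^F$ reduces the $h^0$ part of (9) to $\partial_t+vX$. The operators $e^{-F}D_ke^F$ have tame coefficients. Set
$$b_0=b_{\rm in}\circ\Phi_{-vt},\qquad b_k=-I\Big(\sum_{l=1}^ke^{-F}D_l\big(e^Fb_{k-l}\big)\Big)\quad(1\le k<N),$$
$$u_\eta=e^{iS/h}e^F\sum_{k<N}h^kb_k.$$
Each $b_k$ is tame and supported in $\{2\le\rho-vt\le3\}$. We extend $u_\eta$ by zero. It is defined for all $\eta\in\mathbb R^J$, and $\pi_*u_\eta(0)=w_{y,v}$.

Since $V_\eta$ is real and $\Delta\rho$ is bounded, $|e^F|\le e^{CT}$ with $C$ **independent of $N$**. All terms of order less than $h^N$ in $\mathcal Du_\eta$ cancel. Hence, for $\eta\in2\mathcal B$,
$$\|\mathcal Du_\eta\|_\infty\le h^Ne^{CT}\operatorname{poly}(T),$$
where $N$ affects only the power of $h$ and the polynomial.

At each time, the support of $\mathcal Du_\eta$ contains at most $e^{CT}$ points of any fibre of $\pi$. Also, $\pi_*$ intertwines the lifted operators with those on $M$. Duhamel's formula therefore gives
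$$\|U_{g^\eta,q}(T)w_{y,v}-\pi_*u_\eta(T)\|\le h^Ne^{C'T}\operatorname{poly}(T),$$
with $C'$ independent of $N$. Fix $N>K(C'+|\beta|)+1$. For small $h$ we conclude that
$$\|U_{g^\eta,q}(T)w_{y,v}-\pi_*u_\eta(T)\|\le e^{\beta T}\qquad(\eta\in2\mathcal B). \tag{10}$$

### 4.4 Averaging the phases

By (4), $F(T,z,\eta)=F(T,z,0)+i\eta\cdot L(z)$. Hence
$$\pi_*u_\eta(T,x)=\sum_{z\in\Gamma_x}A(z)\,p_z(\eta)\,e^{i\eta\cdot L(z)},\qquad A(z)=e^{iS(T,z)/h+F(T,z,0)}.$$
The $p_z$ are polynomials of bounded degree with coefficients bounded by $\operatorname{poly}(T)$. Also $|L(z)|\le\operatorname{poly}(T)$.

For any polynomial $p$ and any $\xi\in\mathbb R^J$, completing the square gives
$$\int p(\eta)e^{i\eta\cdot\xi}\,d\nu_{\bar\eta}=e^{i\bar\eta\cdot\xi-R^2|\xi|^2/2}\int p(\eta+iR^2\xi)\,d\nu_{\bar\eta}.$$
Apply this to the polynomial equal to $p_z\overline{p_{z'}}$ on $\mathbb R^J$, with $\xi=L(z)-L(z')$. The last integral is then bounded by $\operatorname{poly}(T)$. Thus
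$$\int_{\mathbb R^J}|\pi_*u_\eta(T,x)|^2\,d\nu_{\bar\eta}\le\operatorname{poly}(T)\sum_{z,z'\in\Gamma_x}|A(z)||A(z')|\,e^{-R^2|L(z)-L(z')|^2/2}.$$
Since $RT^{-B}=T$, Lemma 4 gives, for each $z$,
$$\sum_{z'\in\Gamma_x}e^{-R^2|L(z)-L(z')|^2/2}\le e^{\epsilon T}+e^{CT-T^2/2}\le2e^{\epsilon T}.$$
Use $2|A(z)||A(z')|\le|A(z)|^2+|A(z')|^2$ and integrate over $x\in M$. We obtain the diagonal bound
$$\int_{\mathbb R^J}\|\pi_*u_\eta(T)\|^2\,d\nu_{\bar\eta}\le\operatorname{poly}(T)\,e^{\epsilon T}\int_{2\le\rho-vT\le3}|A(z)|^2\,dz. \tag{11}$$

### 4.5 The diagonal term

Substitute $z=\Phi_{vT}z_0$ in the last integral. Since $\operatorname{div}X=\Delta\rho$, the Jacobian cancels the $\Delta\rho$ term in $|A|^2$ exactly.

Write $z_0$ in polar coordinates $(r,\xi)\in[2,3]\times S_y^*M$, in which the volume density is uniformly bounded. The remaining exponent is
$$\frac2v\int_r^{r+vT}\operatorname{Re}q\big(v\cdot\varphi^s(y,\xi)\big)\,ds,$$
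where $v\cdot$ denotes dilation in the fibre. Since $|v-1|\le2\delta$ and $\|q-q_0\|_\infty\le\epsilon$, this is at most
$$2\int_0^T\operatorname{Re}q_0(\varphi^s(y,\xi))\,ds+(2\epsilon+C_{q_0}\delta)T+C_{q_0}.$$
Choose $\delta<1/4$ with $C_{q_0}\delta\le\epsilon$. Integrating over $y\in M$ and using (6), we get
$$\int_M\int_{2\le\rho-vT\le3}|A(z)|^2\,dz\,dy\le Ce^{(2\beta+3\epsilon)T}. \tag{12}$$

By (7) and (10)–(12), the integral in Proposition 5 is at most
$$h^{-d}\operatorname{poly}(T)\,e^{(2\beta+4\epsilon)T}+O(h^\infty).$$
This proves the proposition. ∎

## 5. Proof of Theorem 3

Keep the data of Section 4, and put
$$\mathcal F_h(\omega,q)=\mathbf 1_G(\omega)\,h^de^{-(2\beta+6\epsilon)T}\,\|U_{g_\omega,q}(T)\Pi_{g_\omega,\delta}\|^2.$$
This function is Borel in $\omega$, and continuous and plurisubharmonic in $q$.

**Step 1: the average over $\Omega$.** Let $\mathcal S$ be as in Proposition 5, and let $q\in\mathcal S$. Define
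$$\theta(\eta)=(h\eta_1/c_1,\dots,h\eta_J/c_J,0,0,\dots),$$
so that $g_{\omega+\theta(\eta)}=(g_\omega)^\eta$. By (1), $\max_{j\le J}\log(1/c_j)=O(T^{1/2})$, while $h=e^{-T/K}$. So for small $h$ and $\eta\in\mathcal B$, all coordinates of $\theta(\eta)$ have absolute value at most $1/J$.

Extend $\mathbb P$ to a measure $\mathbb P^+$ by using $2^{-J}$ times Lebesgue measure on $\mathbb R^J$ in the first $J$ coordinates. Extend $\mathcal F_h$ by zero. Translation invariance gives
$$\nu_0(\mathcal B)\int\mathcal F_h(\omega,q)\,d\mathbb P=\int\Big[\int_{\mathcal B}\mathcal F_h(\omega'+\theta(\eta),q)\,d\nu_0(\eta)\Big]d\mathbb P^+(\omega').$$

The bracket vanishes unless $\omega^0=\omega'+\theta(\eta^0)\in G$ for some $\eta^0\in\mathcal B$. Such $\omega'$ lie in a set of measure at most $(1+1/J)^J\le e$. For each of them, apply Proposition 5 to $g=g_{\omega^0}$, in the variable $\eta-\eta^0\in2\mathcal B$ and with $\bar\eta=-\eta^0$. It shows that the bracket is at most $1$.

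Since $\nu_0(\mathcal B)\ge1-2Je^{-T^2/2}\ge1/2$, we get $\int\mathcal F_h\,d\mathbb P\le2e$ for small $h$, uniformly on $\mathcal S$. For the remaining $h\le1/2$ we use $\|U_{g,q}(T)\|\le e^{CT}$. Thus
$$\mathcal M(q)=\sup_{0<h\le1/2}\int\mathcal F_h(\omega,q)\,d\mathbb P$$
is bounded on every such $\mathcal S$.

It follows that $\mathcal M$ is bounded on a neighbourhood of $q_0$. Otherwise, since $\mathcal Q$ is metrizable, $\mathcal M$ would be unbounded along a sequence converging to $q_0$, and such a sequence is a bounded set. So there are $l$, $C_0$ and $0<\kappa\le\epsilon$ such that
$$\mathcal M(q)\le C_0\qquad\text{whenever }\|q-q_0\|_{C^l}\le\kappa. \tag{13}$$

**Step 2: a supremum over symbols.** Let $(f_k)$ be an orthonormal Laplace eigenbasis on $\Sigma$. Choose $s_k=c\,k^{-p}$, with $p$ large and $c>0$ small, so that $\sum s_k\|f_k\|_{C^l}\le\kappa$. The set
$$\mathcal N=\Big\{q\in\mathcal Q:\sum_k|\langle q-q_0,f_k\rangle|/s_k<\tfrac12\Big\}$$
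is an open neighbourhood of $q_0$ on which $\|q-q_0\|_\infty\le\epsilon$.

For $w\in\mathbb C^n$, put $q(w)=q_0+\sum_{k\le n}w_ks_kf_k$. If $\sum|w_k|<1/2$, the Poisson inequality in each variable gives
$$\mathcal F_h(\omega,q(w))\le\prod_{k\le n}\frac{1+|w_k|}{1-|w_k|}\int_{\mathbb T^n}\mathcal F_h(\omega,q(w'))\,dw'\le e^2\int_{\mathbb T^n}\mathcal F_h(\omega,q(w'))\,dw'.$$
Here $dw'$ is Haar probability measure on the torus $\{|w_k'|=1\}$, where (13) applies.

Take the supremum over $w$, integrate in $\omega$, and let $n\to\infty$. Eigenfunction expansions converge in $\mathcal Q$, so monotone convergence gives
$$\int\sup_{q\in\mathcal N}\mathcal F_h(\omega,q)\,d\mathbb P\le e^2C_0.$$
Therefore the sum of $h^2\sup_{\mathcal N}\mathcal F_h$ over $h=1/2,1/3,\dots$ is almost surely finite, and its terms tend to zero. For almost every $\omega\in G$ and all sufficiently small such $h$, we obtain
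$$\sup_{q\in\mathcal N}\|U_{g_\omega,q}(T)\Pi_{g_\omega,\delta}\|\le h^{-d/2-1}e^{(\beta+3\epsilon)T}\le h^{-d}e^{(\beta+3\epsilon)T}. \tag{14}$$

**Step 3: one null set for all symbols.** Fix integers $m,K\geq1$ and rationals $\beta$ and $\epsilon>0$. As $q_0$ varies, the neighbourhoods from Step 2 cover the separable metrizable space $\mathcal Q$. Choose a countable subcover $(\mathcal N_i)$ with centres $q_i$. Discard the null sets in (14) for all $i$ and all choices of $(m,K,\beta,\epsilon)$.

Let $\omega\in\Omega_A$ be a remaining point and $g=g_\omega$. Let $q\in\mathcal Q$, $\beta'>\beta_g(q)$ and $K$ be given. Choose rationals $\beta$ and $\epsilon>0$ with
$$\beta_g(q)<\beta-\epsilon,\qquad\beta+3\epsilon<\beta'.$$
By (F2) and (2), we have $\omega\in G(m,q,\beta-\epsilon)$ for some $m$. In the cover associated with $(m,K,\beta,\epsilon)$, choose $\mathcal N_i\ni q$. Since $\|q-q_i\|_\infty\le\epsilon$, we have $\omega\in G(m,q_i,\beta)$. So (14) holds on the neighbourhood $\mathcal N_i$ of $q$. This proves Theorem 3. ∎

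## 6. Proof of Theorem 1

Let $g$ satisfy the conclusion of Theorem 3. Put $h=1/\lfloor\lambda_n\rfloor$ and $E=h^2\lambda_n^2/2$. Then $E\to1/2$ and
$$\|(P_g-E)u_n\|=o\big(h/\log(1/h)\big). \tag{15}$$
Thus $u_n$ concentrates microlocally on $S^*M$, and $\langle Au_n,u_n\rangle=\langle Qu_n,u_n\rangle+o(1)$ whenever $q=\sigma_A$ on $S^*M$. It suffices to show that $\langle Qu_n,u_n\rangle\to0$ for real $q\in\mathcal Q$ with $\int q\,d\mu_L=0$.

Fix $r>0$ and $K\in\mathbb N$, and put
$$H_r=\{\zeta\in\mathbb C:|\zeta|\le r,\ \operatorname{Re}\zeta\ge0\},\qquad\beta=\beta_g(rq)+r^2.$$
By (F3), the function $s\mapsto\beta_g(sq)$ is nonnegative and nondecreasing on $[0,\infty)$. So $\beta_g(\zeta q)<\beta$ for all $\zeta\in H_r$. By Theorem 3 and compactness of $H_r$, there is $\delta>0$ such that, for large $n$,
$$\|U_{g,\zeta q}(T)\Pi_{g,\delta}\|\le e^{(\beta+d/K)T}\qquad(\zeta\in H_r). \tag{16}$$

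Let $u=\Pi_{g,\delta}u_n/\|\Pi_{g,\delta}u_n\|$. Then $\|u-u_n\|\to0$, and $u$ also satisfies (15). Consider the entire function
$$f(\zeta)=\langle U_{g,\zeta q}(T)u,\ U_{g,0}(T)u\rangle.$$
It has the following properties:

- $f(0)=1$.
- $|f|\le1$ on the imaginary axis, because $U_{g,\zeta q}(T)$ is unitary there.
- $\log|f|\le(\beta+d/K)T$ on $H_r$, by (16).

The harmonic measure of the circular part of $\partial H_r$ at a real point $s\in(0,r)$ is $\frac4\pi\arctan(s/r)$. Since $\log|f|$ is subharmonic,
$$\log|f(s)|\le(\beta+d/K)\,T\cdot\frac4\pi\arctan\frac sr.$$
Divide by $s$ and let $s\downarrow0$, with $n$ fixed. This gives
$$\operatorname{Re}f'(0)\le\frac{4T}{\pi r}\Big(\beta+\frac dK\Big).$$

On the other hand, Duhamel's formula gives
$$f'(0)=\int_0^T\langle Q\,U_{g,0}(t)u,\ U_{g,0}(t)u\rangle\,dt.$$
By (15), $\|U_{g,0}(t)u-e^{-itE/h}u\|=o(1)$ uniformly for $0\le t\le T$. Hence $f'(0)=T(\langle Qu_n,u_n\rangle+o(1))$, and
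$$\limsup_{n\to\infty}\langle Qu_n,u_n\rangle\le\frac4\pi\Big(\frac{\beta_g(rq)}r+r+\frac d{Kr}\Big).$$
Let $K\to\infty$ and then $r\to0$. By (F3), the right side tends to $0$. The same argument applied to $-q$ completes the proof. ∎

## 7. Proof of Theorem 2

Let $g$ satisfy the conclusion of Theorem 3, and let $a\in C^\infty(M;\mathbb R)$.

**Lemma 7.** *Let $\beta_g(-a)<\beta'<H$. There is $C$ such that $\mathcal P(\tau)$ is invertible and $\|\mathcal P(\tau)^{-1}\|_{L^2\to L^2}\le|\tau|^C$ whenever $|\operatorname{Re}\tau|\ge C$ and $\beta'\le\operatorname{Im}\tau\le H$.*

**Proof.** Complex conjugation exchanges $\mathcal P(\tau)$ and $\mathcal P(-\bar\tau)$, so we may assume $\operatorname{Re}\tau>0$. Put
$$h=1/\lfloor\operatorname{Re}\tau\rfloor,\qquad z=h^2\tau^2/2,\qquad q=-h\tau a.$$
Then $z=\frac12+O(h)$, $\operatorname{Im}z/h=\operatorname{Im}\tau+O(h)$, and $q\to-a$ in $\mathcal Q$ as $h\to0$.

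Choose $\beta\in(\beta_g(-a),\beta')$ and $K$ with $K(\beta'-\beta)\ge d+1$. Take $\delta$ from Theorem 3 with $q_0=-a$. For small $h$,
$$e^{-T\operatorname{Im}z/h}\,\|U_{g,q}(T)\Pi_{g,\delta}\|\le2h. \tag{17}$$

Let $u\in H^2$, and put $f=\frac12h^2\mathcal P(\tau)u=(P_g+ihq-z)u$, where $q$ acts by multiplication. This operator is semiclassically elliptic away from $S^*M$. Also $q-Q=\operatorname{Op}_h((1-\chi_*)q)$. The elliptic estimate therefore gives
$$\|(1-\Pi_{g,\delta})u\|+\|(q-Q)u\|\le C\|f\|+O(h^\infty)\|u\|. \tag{18}$$
Duhamel's formula reads
$$u=e^{iTz/h}U_{g,q}(T)u+\frac ih\int_0^Te^{itz/h}U_{g,q}(t)(P_g+ihQ-z)u\,dt.$$
For $0\le t\le T$ we have $\|e^{itz/h}U_{g,q}(t)\|\le h^{-C}$. Using (17) and (18), we get
$$\|u\|\le\big(2h+O(h^\infty)\big)\|u\|+h^{-C'}\|f\|.$$
For small $h$ the first term can be absorbed on the left. Since $\mathcal P(\tau):H^2\to L^2$ is Fredholm of index zero, the lemma follows. ∎

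**Proof of part 1.** The spectrum is discrete and lies in a horizontal strip [Le]. Lemma 7 therefore gives $\operatorname{Im}\tau\le\beta_g(-a)+\epsilon$ for all but finitely many eigenvalues. If $\tau$ is an eigenvalue for the damping $a$, then $\bar\tau$ is an eigenvalue for $-a$. This gives $-\operatorname{Im}\tau\le\beta_g(a)+\epsilon$, again with finitely many exceptions. By (2), these are the asserted bounds.

**Proof of part 2.** Suppose $a\ge0$ and $a\not\equiv0$. The function $s\mapsto\beta_g(-sa)$ is nonincreasing, vanishes at $0$, and has derivative $-\bar a<0$ there. Hence $\beta_g(-a)<0$.

On the energy space $\mathcal E=(H^1/\mathbb C)\times L^2$, the operator
$$\mathcal A(u_0,u_1)=(u_1,\ \Delta u_0-2au_1)$$
generates a contraction semigroup and has compact resolvent. It has no nonzero imaginary eigenvalue, by unique continuation. Zero is not an eigenvalue either: an element of the kernel has $u_1$ constant and $\Delta u_0=2au_1$, so integration gives $u_1=0$ and $u_0$ constant.

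The resolvent of $\mathcal A$ at $\zeta=-i\tau$ is expressed through $\mathcal P(\tau)^{-1}$. By Lemma 7 and elliptic regularity, it is holomorphic and polynomially bounded in a strip $-c\le\operatorname{Re}\zeta\le1$ with $c>0$. For large $k$,
$$e^{t\mathcal A}(2-\mathcal A)^{-k}=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=1}e^{t\zeta}(2-\zeta)^{-k}(\zeta-\mathcal A)^{-1}\,d\zeta.$$
Shifting the contour to $\operatorname{Re}\zeta=-c$ shows that this operator has norm $O(e^{-ct})$. This proves part 2 for $s\geq k$. Interpolation with the contraction bound gives it for $0<s<k$, with rate $cs/k$. ∎
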